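\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hh}{\widehat h}
\newcommand{\hchi}{\widehat\chi}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ch}{\operatorname{ch}}

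\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Nef dimension and Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ambro conjectured that a nef log canonical divisor which is not big
vanishes on a covering family of curves. We prove this in every
dimension and every characteristic, unless the last non-zero power of
the divisor is orthogonal to the boundary, to the singular locus and
to all Chern classes. The theorem holds more generally for nef real
classes that dominate the log canonical class, and in that generality
the exception does occur. We deduce that a nef real class on a complex
projective Calabi--Yau manifold is semi-ample as soon as its last
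non-zero power has a non-zero Chern number.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper gives a numerical criterion for a nef divisor on a log
minimal model to vanish on a covering family of curves.

Let $\alpha$ be a nef class on a normal projective variety $X$ of
dimension $d$. Its {\em numerical dimension} $\nu$ is the largest
integer with $\alpha^\nu\not\equiv 0$. Its {\em nef dimension}
$n(\alpha)$, introduced by Tsuji~\cite{Ts} and Bauer et
al.~\cite{BCE}, is the dimension of the quotient of $X$ by the curves
through very general points on which $\alpha$ has degree zero. One has
$\nu\le n(\alpha)\le d$, and the nef dimension is called {\em maximal}
if $n(\alpha)=d$. Ambro~\cite{Am1,Am2} showed that in characteristic
zero, granting the Log Minimal Model Program and Log Abundance in
lower dimensions, Log Abundance amounts to the following statement.

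\begin{conj}[Ambro]\label{conj}
Let $(X,B)$ be a projective Kawamata log terminal pair with $K+B$ nef.
If $K+B$ has maximal nef dimension, then it is big.
\end{conj}

In characteristic zero this now follows from the proof of Log
Abundance in the preprint~\cite{OA1}; see also~\cite{CP,HJL}. The
analogue for nef {\em rational} classes on Calabi--Yau varieties is
proved in~\cite{OA2}. These results leave two directions open. The
first is positive characteristic, where abundance is known for
threefolds if $p>42$~\cite{BWX}, while the proofs just cited depend on
extension theorems and on other tools from characteristic zero. The
second is that of {\em irrational} nef classes, which one must
understand in order to describe the nef cone. For these the literal
analogue of Conjecture~\ref{conj} is false, already on abelian
surfaces.

We treat both directions at once. If $\alpha$ is the pullback of an
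ample class by a fibration, then $\alpha^\nu$ is a multiple of the
class of a general fibre. So even when no fibration is known, the
products of $\alpha^\nu$ with the Chern classes of $X$ play the role
of the Chern classes of a fibre. Our main result says that if the nef
dimension is maximal, then this would-be fibre is smooth, does not
meet the boundary, and has the Chern classes of an abelian variety.

\begin{thm}\label{main}
Let $X$ be a normal projective variety over an algebraically closed
field of any characteristic, and let $B$ be an effective $\R$-divisor
with $K+B$ $\R$-Cartier. Let $\alpha\in N^1(X)_\R$ be a nef class of
numerical dimension $\nu$ such that $\alpha-(K+B)$ is
pseudo-effective. If $\alpha$ has maximal nef dimension, then:
\begin{itemize}
\item[(1)] $\alpha^\nu\cdot W=0$ for every $\nu$-dimensional
subvariety $W$ contained in $\Sing X\cup\Supp B$.
\item[(2)] $\alpha^\nu\cdot\bigl(c_j(X_\reg)\cap z\bigr)=0$ for every
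$j\ge1$ and every cycle $z$ of dimension $\nu+j$ on $X_\reg$.
\end{itemize}
\end{thm}

The numbers in (2) are well defined because of (1). No condition is
imposed on the singularities of $(X,B)$, and the proof uses neither
the Minimal Model Program nor resolution of singularities. Taking
$\alpha=K+B$ proves Conjecture~\ref{conj}, in every dimension and
characteristic, for all pairs that violate (1) or (2). For smooth
varieties this reads as follows.

\begin{cor}\label{charp}
Let $X$ be a smooth projective variety in any characteristic, with $K$
nef of numerical dimension $\nu$. If $c_j(X)\cdot K^\nu\not\equiv0$
for some $j\ge 1$, then $X$ is covered by curves $C$ with
$K\cdot C=0$.
\end{cor}

Over the complex numbers, a reduction argument turns the method into a
sharp upper bound for the nef dimension. By a {\em Chern polynomial}
we mean a homogeneous polynomial with rational coefficients in the
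Chern classes.

\begin{thm}\label{bound}
Let $X$ be a smooth complex projective variety, and let $\alpha$ be a
nef real class such that $K$ and $\alpha-K$ are pseudo-effective. If
$\Phi(X)\cdot\alpha^\nu\not\equiv0$ for a Chern polynomial $\Phi$ of
degree $j$, then
$$
n(\alpha)\le \dim X-j .
$$
\end{thm}

\begin{cor}\label{cy}
Let $X$ be a smooth complex projective variety with $K\equiv0$, and
let $\alpha$ be a nef real class. If $\Phi(X)\cdot\alpha^\nu\ne0$ for
some Chern polynomial $\Phi$ of degree $\dim X-\nu$, then $\alpha$ is
the class of a semi-ample $\R$-divisor.
\end{cor}

In particular such a class is a non-negative combination of rational
nef classes. Theorem~\ref{bound} and Corollary~\ref{cy} use the
existence of good minimal models from~\cite{OA1,HJL}.
Theorem~\ref{main} does not.

Criteria of this kind go back to Wilson~\cite{Wi} and
Oguiso~\cite{Og}, who treated integral nef classes with
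$c_2\cdot\alpha>0$ on Calabi--Yau threefolds. Later results
include~\cite{LOP,LP} and, for threefolds in positive characteristic,
\cite{Du}. These works apply Riemann--Roch to the powers of a line
bundle in order to produce sections. Our argument does not look for
sections of multiples of $\alpha$. We first show that maximal nef
dimension makes the Seshadri constants of $m\alpha+A$, for a fixed
ample $A$, tend to infinity. Up to a small twist, Frobenius direct
images and bundles of principal parts then contain trivial subsheaves
of full rank. Comparing spaces of sections gives (1) in the first case
and (2) in the second. Frobenius evaluation maps and determinants of
jets are also central to the proofs of non-vanishing
in~\cite{OA1,CP,HJL}, where they bound multiplicities of divisors, and
those proofs suggested their use here. The link between Seshadri
constants and Frobenius powers of the maximal ideal comes
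from~\cite{MS}.

We do not prove Conjecture~\ref{conj} in full in positive
characteristic. What remains is the case in which (1) and (2) hold, as
they do for fibrations by abelian varieties. In the generality of
Theorem~\ref{main} this case cannot be removed
(Example~\ref{sharp}).

\section{Preliminary}

Varieties are integral and defined over an algebraically closed field
$k$. We take $k$ uncountable; over a countable field, the nef
dimension is defined after extending scalars. We fix a norm on the
space $N^1(X)_\R$ of numerical classes of $\R$-Cartier divisors, and
write line bundles additively when convenient.

\subsection{Negligible sets}

Let $X$ be a projective variety of dimension $d$, let $A$ be a very
ample divisor, and let $\alpha$ be a nef class. Throughout,
$$
\nu=\max\{j\ ;\ \alpha^j\cdot A^{d-j}>0\},\qquad e=d-\nu .
$$
Let $W$ be a subvariety of dimension $w\ge j$. Every $j$-dimensional
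subvariety $V\subset W$ is a component of a proper intersection of $W$
with $w-j$ members of $|tA|$, for some $t$. Since $\alpha$ is nef,
\begin{equation}\label{sub}
\alpha^j\cdot A^{w-j}\cdot W=0\quad\Longrightarrow\quad
\alpha^j\cdot V=0 .
\end{equation}
In particular $\alpha^{\nu+1}$ vanishes on all $(\nu+1)$-cycles.

A closed subset of $X$ is {\em negligible} if $\alpha^\nu\cdot V=0$
for each of its $\nu$-dimensional subvarieties $V$. An open subset $U$
is {\em large} if its complement is negligible. For such $U$, the
localization sequence for Chow groups shows that
$z\mapsto\alpha^\nu\cdot\overline z$ defines a linear form
$$
\int_\alpha\colon CH_\nu(U)_\Q\longrightarrow\R .
$$
If $U$ is smooth and large, a class $\gamma\in CH^j(U)_\Q$ is called
{\em $\alpha$-null} if $\int_\alpha\gamma\cap z=0$ for all
$z\in CH_{\nu+j}(U)$. These classes form a graded ideal, and the
notion is unchanged if $U$ is replaced by a smaller large open set.
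For $U=X$ it means that $\gamma\cdot\alpha^\nu\equiv0$.

\subsection{Vanishing and Riemann--Roch}

We use two theorems valid on projective schemes in any characteristic.
{\em Fujita's vanishing theorem}~\cite{Fuj} says that for a coherent
sheaf $\cF$ and an ample divisor $A$ there is $s_0$ such that
$H^i(\cF(sA+N))=0$ for all $i>0$, all $s\ge s_0$ and all nef line
bundles $N$. The {\em Riemann--Roch theorem}
\cite[Theorem 18.3]{Ful} attaches to $\cF$ a class $\tau(\cF)$ in the
rational Chow group of its support. Its degree is $\chi(\cF)$, and its
top-dimensional term is the cycle of $\cF$. It commutes with
restriction to open sets, and
$\tau(\cE\otimes\cF)=\ch(\cE)\cap\tau(\cF)$ for vector bundles $\cE$.

\subsection{Jets}

The Seshadri constant of an ample $\Q$-divisor $P$ at a smooth point
$x$ is $\varepsilon(P,x)=\inf_{C\ni x}(P\cdot C)/\mult_xC$. A line
bundle $M$ {\em generates $l$-jets at $x$} if
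$H^0(M)\to M\otimes\cO_x/\fm_x^{l+1}$ is onto. In that case $aM$
generates $al$-jets at $x$ for all $a\ge1$. If $\varepsilon(P,x)>c$
for an integer $c$, then $lP$ generates $cl$-jets at $x$ for all large
and divisible $l$. This is \cite[Theorem 5.1.17]{Laz}; the proof, by
vanishing on the blow-up, works in any characteristic.

On a smooth variety, the bundle $\cP^l(M)$ of principal parts has
fibre $M\otimes\cO_x/\fm_x^{l+1}$ at $x$. It has a filtration by
subbundles with graded pieces $\Sym^j\Omega^1\otimes M$,
$0\le j\le l$.

\section{Nef reduction}

We recall the existence theorem; see~\cite{CTX} for real classes and
arbitrary characteristic.

\begin{thm}[\cite{Ts,BCE}]\label{nefred}
Let $\alpha$ be a nef class on a normal projective variety $X$. There
is a dominant rational map $X\dashrightarrow Y$ with connected fibres,
which is a proper morphism over a dense open subset of $Y$, with the
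following properties. The class $\alpha$ is numerically trivial on the
general fibre, and a curve $C$ through a very general point of $X$ is
contracted if and only if $\alpha\cdot C=0$.
\end{thm}

By definition $n(\alpha)=\dim Y$. If the nef dimension is maximal,
then some smooth point lies on no curve with $\alpha\cdot C=0$. We now
convert this property into a statement about jets.

For each positive integer $m$, fix a line bundle $A_m$ such that the
classes $A_m-m\alpha$ are ample and bounded.

\begin{prop}\label{sesh}
Let $x$ be a smooth point of a projective variety $X$, and assume that
$\alpha\cdot C>0$ for all curves $C$ through $x$. If $s$ is large
enough, then
$$
\lim_{m\to\infty}\varepsilon(A_m+sA,x)=\infty .
$$
\end{prop}

\begin{proof}
We first bound the degrees of the equations of $X$, by the regularity
argument of Mumford~\cite{Mu}. By Fujita's theorem on $X$ and on
$X\times X$, for $s$ large each of the bundles $H=A_m+sA$ satisfies
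$$
H^i(X,jH)=0,\qquad
H^1\bigl(X\times X,\cI_\Delta\otimes(jH\boxtimes H)\bigr)=0
\qquad(i,j\ge1).
$$
By the second vanishing, the section ring of $H$ is generated in
degree one. Hence $H$ is very ample, and the ideal sheaf $\cI_X$ of
the embedding by $|H|$ has $H^1(\cI_X(j))=0$ for $j\ge0$. The first
vanishing then shows that $\cI_X$ is $(d+2)$-regular. So for every
$m$, the variety $X$ is cut out by forms of degree $d+2$.

Fix an integer $t\ge1$, and let $\ell$ be the length of
$\cO_x/\fm_x^t$. In the embedding by $|H|$, let $\Lambda$ be the
linear span of $\Spec\cO_x/\fm_x^t$. Then $\dim\Lambda<\ell$, and
$X\cap\Lambda$ is the base locus of the sections of
$H\otimes\fm_x^t$. A component of $X\cap\Lambda$ of codimension $c$ in
$\Lambda$ is a component of the intersection of $\Lambda$ with $c$
hypersurfaces of degree $d+2$. By B\'ezout's theorem its degree is at
most $(d+2)^\ell$.

Suppose that $x$ is not isolated in $X\cap\Lambda$. Cutting with
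hyperplanes through $x$, we get a curve $C\ni x$ with
$H\cdot C\le(d+2)^\ell$. Therefore
$$
A\cdot C\le (d+2)^\ell,\qquad 0<\alpha\cdot C\le (d+2)^\ell/m .
$$
Curves of bounded $A$-degree fall into finitely many numerical
classes, so this is impossible for $m$ large. For such $m$, every
curve $C\ni x$ admits a section of $H\otimes\fm_x^t$ which does not
vanish identically on it. Thus $H\cdot C\ge t\mult_xC$, and
$\varepsilon(H,x)\ge t$.
\end{proof}

\begin{cor}\label{jets}
Under the assumptions of Proposition~\ref{sesh}:
\begin{itemize}
\item[(i)] For all $c,\eta>0$ there is an ample $\Q$-divisor
$P\equiv a\alpha+\delta$ with $a\ge0$, $\|\delta\|<\eta$ and
$\varepsilon(P,x)>c$.
\item[(ii)] For $l$ in an infinite set of positive integers there are
line bundles $M_l\equiv a_l\alpha+\delta_l$ which generate $l$-jets at
$x$, with $a_l\ge0$ and $\|\delta_l\|=o(l)$.
\end{itemize}
\end{cor}

\begin{proof}
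For (i), take $P=(A_m+sA)/t$, choosing first $t$ and then $m$ large.
For (ii), apply (i) with $c=1$ and $\eta\to0$, and take large and
divisible multiples.
\end{proof}

\section{The singular locus}

In characteristic $p$, we let $q$ run through the powers of $p$, and
write $F$ for the $q$-th power Frobenius morphism. For a closed point
$w$ of a $d$-dimensional variety, let $a_q(w)$ be the largest rank of
a free direct summand of $F_*\cO_w$. The limit
$s(w)=\lim a_q(w)/q^d$ exists~\cite{Tu}, and is called the
$F$-signature. The next lemma combines results of~\cite{HL}
and~\cite{AE}.

\begin{lem}\label{gap}
There is a constant $\theta_d>0$, depending only on $d$, such that
$s(w)\le1-\theta_d$ for every singular closed point $w$ of a normal
$d$-dimensional variety in positive characteristic.
\end{lem}

\begin{proof}
Put $R=\cO_w$. We may assume that $s(w)>0$, and then $R$ is
Cohen--Macaulay~\cite{HL}. Write $F_*R=R^{a_q}\oplus M$. The module
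$M$ is maximal Cohen--Macaulay of rank $q^d-a_q$, so it is generated
by $(q^d-a_q)\mult R$ elements. The minimal number of generators of
$F_*R$ is the length of $R/\fm^{[q]}$. Hence the Hilbert--Kunz
multiplicity satisfies
$$
e_{HK}\le 1+(1-s(w))\mult R\le 1+(1-s(w))\,d!\,e_{HK}.
$$
By~\cite{AE}, a formally unmixed local ring of dimension $d$ which is
not regular has $e_{HK}\ge1+\epsilon_d$, where $\epsilon_d>0$ depends
only on $d$. We can take $\theta_d=\epsilon_d/(d!(1+\epsilon_d))$.
\end{proof}

We write $h^0(X|W,L)$ for the rank of the restriction map
$H^0(X,L)\to H^0(W,L)$. The following inequality holds in any
characteristic.

\begin{prop}\label{frob}
Let $X$ be a normal projective variety of dimension $d$, and let
$W\subset\Sing X$ be a subvariety. Let $P=P_1+P_2$ be a sum of ample
$\Q$-divisors such that $\varepsilon(P_1,x)>d$ at some smooth point
$x$, and $P_2-K$ is $\Q$-linearly equivalent to an effective divisor.
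If $L$ is a Cartier divisor with $L-P$ ample, then
$$
d!\,\theta_d\,h^0(X|W,L)\le (L+P)^d-(L-P)^d .
$$
\end{prop}

\begin{proof}
Choose $t$ such that $tP_1$ and $tP_2$ are Cartier, $tP_1$ generates
$td$-jets at $x$, and $|tP_2|$ and $|tP_2-tK|$ are not empty. Of the
hypotheses on $P_1$ and $P_2$ we use only this and ampleness. If $k$
has characteristic zero, spread out all the data over a finitely
generated ring. The hypotheses, the rank $h^0(X|W,L)$ and the
intersection numbers are preserved on the geometric fibre over a
general closed point. So we may assume that $k$ is uncountable of
characteristic $p>0$.

Choose a Cartier divisor $G$ with $|G-bK|\ne\emptyset$ for
$0\le b<t$. Write $q-1=at+b$ with $0\le b<t$, and set
$$
N=q^d,\qquad P_q=(a+1)tP+G .
$$
The divisor $(a+1)tP_1$ generates $d(q-1)$-jets at $x$, so its
sections map onto $\cO_x/\fm_x^{[q]}$. By Nakayama's lemma, $N$ of
them form a basis of $k(X)$ over $k(X)^q$. Both $P_q$ and
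$P_q+(1-q)K$ are linearly equivalent to the sum of $(a+1)tP_1$ and an
effective divisor. Hence each of them also has $N$ sections forming
such a basis.

Let $u_1,\dots,u_N\in H^0(P_q)$ be the first basis. The semilinear map
$(s_i)\mapsto\sum s_i^qu_i$ is injective, so
\begin{equation}\label{up}
N\,h^0(L)\le h^0(qL+P_q).
\end{equation}
By duality for $F$, the dual of the reflexive sheaf $F_*\cO(-P_q)$ is
$F_*\cO(P_q+(1-q)K)$. The second basis therefore gives an injection
$$
\varphi\colon F_*\cO(-P_q)\longrightarrow\cO_X^{\oplus N}.
$$
Let $r_q$ be the rank of $\varphi\otimes k(W)$. At a very general
closed point $w\in W$, the map $\varphi\otimes k(w)$ has rank $r_q$
for every $q$. Then $F_*\cO_w$ maps onto a free module of rank $r_q$,
so $r_q\le a_q(w)$.

Choose a set $I$ of $N-r_q$ indices such that the coordinate subspace
$k(W)^I$ meets the image of $\varphi\otimes k(W)$ only in zero. Let
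$V\subset H^0(L)$ be a complement to $H^0(\cI_W\otimes L)$. Inside
$H^0(L)^{\oplus N}$, the subspace $V^I$ then meets
$\varphi(H^0(qL-P_q))$ only in zero. Hence
\begin{equation}\label{down}
h^0(qL-P_q)+(N-a_q(w))\,h^0(X|W,L)\le N\,h^0(L).
\end{equation}
Finally, $qL\pm P_q$ differs from $(a+1)t(L\pm P)$ by one of finitely
many Cartier divisors, so $h^0(qL\pm P_q)/N$ tends to
$(L\pm P)^d/d!$. Combine \eqref{up} and \eqref{down}, divide by $N$,
and apply Lemma~\ref{gap}.
\end{proof}

\begin{prop}\label{sing}
Under the assumptions of Theorem~\ref{main}, the singular locus of $X$
is negligible.
\end{prop}

\begin{proof}
Let $W\subset\Sing X$ be a subvariety of dimension $\nu$. By Fujita's
theorem, we can fix $s\ge1$ such that $H_m=A_m+sA$ satisfies
$$
h^0(X|W,H_m)=\chi(W,H_m)
=\frac{\alpha^\nu\cdot W}{\nu!}\,m^\nu+O(m^{\nu-1}).
$$
The classes $\beta_m=H_m-m\alpha$ are bounded, and $\beta_m-A$ is
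ample.

Let $\eta>0$ be small. Take $P_1$ as in Corollary~\ref{jets}(i), with
$c=d$. Take a $\Q$-Cartier $\Q$-divisor $P_2$ such that $P_2-\alpha$
is ample of norm less than $\eta$. Then $P_2-(K+B)$ is big, so $P_2-K$
is $\R$-linearly equivalent to an effective divisor. As it has
rational coefficients, it is also $\Q$-linearly equivalent to one.

We have $P=P_1+P_2\equiv a\alpha+\delta$ with $\|\delta\|<2\eta$, and
$H_m-P$ is ample for $m$ large. Since $\alpha^{\nu+1}\equiv0$,
$$
(H_m\pm P)^d=\binom d\nu m^\nu\,
\alpha^\nu\cdot(\beta_m\pm\delta)^e+O(m^{\nu-1}).
$$
Apply Proposition~\ref{frob} to $L=H_m$, divide by $m^\nu$, and let
$m\to\infty$ with $P$ fixed. This gives
$\alpha^\nu\cdot W\le C\eta$, with $C$ independent of $\eta$. Hence
$\alpha^\nu\cdot W=0$.
\end{proof}

\section{Principal parts and Chern classes}

In this section $X$ is any projective variety, not necessarily normal,
and $\alpha$ is a nef class with $\nu\ge1$. By Dirichlet's
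approximation theorem there are line bundles $L_m$, for $m$ in an
infinite set of positive integers, with $L_m-m\alpha\to0$. We may
assume that all $L_m+A$ are nef. For a coherent sheaf $\cF$ put
$$
\hh^i(\cF)=\limsup_{m}\frac{h^i(\cF\otimes L_m)}{m^\nu/\nu!},
\qquad
\hchi(\cF)=\lim_m\frac{\chi(\cF\otimes L_m)}{m^\nu/\nu!}.
$$
By Riemann--Roch the second limit exists, and equals the degree of
$\alpha^\nu$ on the $\nu$-dimensional part of $\tau(\cF)$.

\begin{lem}\label{hat}
\begin{itemize}
\item[(i)] If $\Supp\cF$ is negligible, then $\hh^i(\cF)=0$ for all
$i$.
\item[(ii)] If $U$ is large, then $\hh^i(\cF)$ and $\hchi(\cF)$ depend
only on $\cF|_U$.
\item[(iii)] If $\dim\Supp\cF\le\nu$, then $\hh^0(\cF)$ is the degree
of $\alpha^\nu$ on the $\nu$-cycle of $\cF$.
\end{itemize}
\end{lem}

\begin{proof}
By Fujita's theorem, for $s$ large we have $\hh^i(\cF(sA))=0$ for
$i>0$, and $\hh^0(\cF(sA))=\hchi(\cF(sA))$. This proves (i) and (iii)
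for $\cF(sA)$. For a general $H\in|A|$ there are exact sequences
$$
0\to\cF((s-1)A)\to\cF(sA)\to\cF(sA)|_H\to0 .
$$
In case (i), the last term has $\hh^i=0$ for all $i$, by induction on
the dimension of the support. In case (iii), the same holds by (i). So
in both cases $\hh^i(\cF(sA))$ does not depend on $s$.

For (ii), let $\cF$ and $\cF'$ be isomorphic over $U$. Extend the
graph of the isomorphism to a coherent subsheaf of $\cF\oplus\cF'$.
Its two projections have kernel and cokernel with negligible support,
so (i) applies.
\end{proof}

Thus $\hh^i$ and $\hchi$ are defined for coherent sheaves on a large
open set $U$. Short exact sequences on $U$ extend to $X$, so they give
the usual inequalities among the $\hh^i$.

\begin{defn}\label{system}
Let $\cV$ be a vector bundle on a large open set $U$. A {\em jet
system} for $\cV$ consists, for $l$ in an infinite set of positive
integers, of a line bundle $M_l$ on $X$ and a vector bundle $\cE_l$ on
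$U$ such that:
\begin{itemize}
\item[(a)] $M_l\equiv a_l\alpha+\delta_l$, with $a_l\ge0$ and
$\|\delta_l\|=o(l)$.
\item[(b)] $\cE_l$ has a filtration by subbundles with graded pieces
$\Sym^j\cV\otimes M_l$, $0\le j\le l$.
\item[(c)] $H^0(U,\cE_l)$ generates $\cE_l$ at the generic point.
\end{itemize}
\end{defn}

\begin{thm}\label{flat}
Assume that $e\ge1$ and that $\cV$ has a jet system. Then
$$
\gamma:=\int_\alpha c_1(\cV)\cdot A^{e-1}\ge0 .
$$
If $\gamma=0$, then $\int_\alpha c_j(\cV)\cap z=0$ for all $j\ge1$ and
all $z\in CH_{\nu+j}(U)$.
\end{thm}

\begin{proof}
Let $\rho$ be the rank of $\cV$, let $R=\binom{l+\rho}{\rho}$ be the
rank of $\cE_l$, and put $v=\alpha^\nu\cdot A^e>0$. The direct sum of
the graded pieces of $\cE_l$ is $\Sym^l(\cV\oplus\cO)\otimes M_l$.

{\em Step 1: the inequality.} By (c) there is an exact sequence
$$
0\to\cO_U^{\oplus R}\to\cE_l\to\cQ_l\to0
$$
with $\cQ_l$ a torsion sheaf. The determinant of the first map defines
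an effective Cartier divisor $D_l$ on $U$, of class
$$
c_1(\cE_l)=R\Bigl(M_l+\frac{l}{\rho+1}\,c_1(\cV)\Bigr).
$$
By (a) and $\alpha^{\nu+1}\equiv0$,
$$
0\le\Delta_l:=\int_\alpha D_l\cdot A^{e-1}
=Rl\Bigl(\frac{\gamma}{\rho+1}+o(1)\Bigr).
$$
Hence $\gamma\ge0$. From now on we assume $\gamma=0$, so that
$\Delta_l=o(Rl)$.

{\em Step 2: for each fixed integer $s\ge1$,}
\begin{equation}\label{count}
\hh^0(\cE_l(slA))=R\,l^e\Bigl(\frac{v\,s^e}{e!}+o(1)\Bigr)
\qquad(l\to\infty).
\end{equation}
For $u$ large we have
$\hh^0(\cO(uA))=\hchi(\cO(uA))=vu^e/e!+O(u^{e-1})$. So the inclusion
$\cO^{\oplus R}\subset\cE_l$ gives the lower bound in~\eqref{count}.

For the upper bound, let $X=X_e\supset X_{e-1}\supset\dots\supset X_0$
be successive very general sections by members of $|A|$. Since
$\nu\ge1$, each $X_i$ is a variety, of dimension $\nu+i$. It meets
$U\setminus D_l$ for every $l$. Choose a positive integer $c$ such
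that $\cV^\vee(cA)$ is generated by its sections over $U$. Then
$\Sym^j\cV$ is a subbundle of a direct sum of copies of $\cO(cjA)$.
Put $t=(c+1)l$. For $i\ge1$, $j\le l$ and $u\le-t$, we have
$$
\lim_m\ \bigl(L_m+M_l+(cj+u)A\bigr)\cdot\alpha^\nu\cdot A^{i-1}
\cdot X_i\le-lv+\delta_l\cdot\alpha^\nu\cdot A^{e-1}.
$$
This is negative for $l$ large, and then the line bundle on the left
has no sections on $X_i$ for $m$ large. By (b),
\begin{equation}\label{start}
\hh^0(\cE_l(uA)|_{X_i})=0\qquad(i\ge1,\ u\le-t).
\end{equation}
In the same way $\hh^0(\cO_{X_1}(uA))=0$ for $u<0$. By
Lemma~\ref{hat}(iii), $\hh^0(\cO_{X_0}(uA))=v$ for all $u$. Hence
$\hh^0(\cO_{X_1}(uA))\le v\max(u+1,0)$.

The sheaf $\cQ_l|_{X_1}$ has support of dimension at most $\nu$, and
its $\nu$-cycle is that of the divisor $D_l|_{X_1}$
\cite[Lemma A.2.6]{Ful}. By Lemma~\ref{hat}(iii) again, we obtain
$$
\hh^0(\cE_l(uA)|_{X_1})\le Rv\max(u+1,0)+\Delta_l
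\qquad(u\in\Z).
$$
For $i\ge2$, the restriction sequences and~\eqref{start} give
$$
\hh^0(\cE_l(uA)|_{X_i})\le
\sum_{-t<u'\le u}\hh^0(\cE_l(u'A)|_{X_{i-1}}).
$$
Summing $e-1$ times, we find for $u\ge0$ that
$$
\hh^0(\cE_l(uA))\le Rv\binom{u+e}{e}+\Delta_l\,(u+t)^{e-1}.
$$
With $u=sl$ and $\Delta_l=o(Rl)$, this is the upper bound
in~\eqref{count}.

{\em Step 3: Riemann--Roch.} Let $\sigma_j$ be the complete symmetric
polynomial of degree $j$ in the Chern roots $x_1,\dots,x_\rho$ of
$\cV$. We claim that
\begin{equation}\label{segre}
\int_\alpha\sigma_j\cdot A^{e-j}=0\qquad(1\le j\le e).
\end{equation}

Extend $\cV\oplus\cO$ to a coherent sheaf $\cW$ on $X$, and let
$g\colon\Proj\Sym\cW\to X$ be the projection. Choose a positive
integer $c'$ such that $\cO(1)+c'g^*A$ is ample, and fix $s>c'$. For
$l$ large, $Rg_*\cO(l)=\Sym^l\cW$, and $M_l+L_m+(s-c')lA$ is nef for
all $m$. Fujita's theorem on $\Proj\Sym\cW$ gives, for $l$ large,
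$$
H^i\bigl(X,\Sym^l\cW\otimes(M_l+L_m+slA)\bigr)=0
\qquad(i>0,\ \text{all } m).
$$
By (b), $\hh^i(\cE_l(slA))=0$ for $i>0$. Therefore
$$
\hh^0(\cE_l(slA))=\hchi(\cE_l(slA))=
\int_\alpha\ch\Sym^l(\cV\oplus\cO)\cdot\exp(M_l+slA)\cap\tau(\cO_U).
$$
Here $M_l$ may be replaced by $\delta_l$, since
$\alpha^{\nu+1}\equiv0$. The part of degree $j$ of the Chern character
is
$$
\frac1{j!}\sum_{\mu_1+\dots+\mu_\rho\le l}
(\mu_1x_1+\dots+\mu_\rho x_\rho)^j
=R\,l^j\Bigl(\frac{\rho!}{(\rho+j)!}\,\sigma_j+O(1/l)\Bigr),
$$
as one sees by comparing the sum with an integral over a simplex. Only
the top term $[U]$ of $\tau(\cO_U)$ contributes to order $Rl^e$. Thus
$$
\lim_l\frac{\hh^0(\cE_l(slA))}{R\,l^e}=
\sum_{j=0}^e\frac{\rho!}{(\rho+j)!}\,\frac{s^{e-j}}{(e-j)!}
\int_\alpha\sigma_j\cdot A^{e-j}.
$$
By~\eqref{count}, this polynomial in $s$ equals $vs^e/e!$ for all
integers $s>c'$. This proves~\eqref{segre}.

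{\em Step 4: arbitrary cycles.} Call a subvariety $W$ {\em good} if it
meets $U\setminus D_l$ for every $l$. Let $W$ have dimension $\nu+j$,
with $1\le j\le e$, and put
$$
\gamma(W)=\int_\alpha c_1(\cV)\cdot A^{j-1}\cap[W\cap U],\qquad
\sigma(W)=\int_\alpha\sigma_j\cap[W\cap U].
$$
Both numbers vanish if $W$ is negligible. If $W$ is good and not
negligible, then $\alpha|_W$ has numerical dimension $\nu$, the open
set $W\cap U$ is large in $W$, and the jet system restricts to $W$.
Applying Steps 1--3 to $W$, we see that every good $W$ has
$\gamma(W)\ge0$, and that $\gamma(W)=0$ implies $\sigma(W)=0$.

Now let $W$ be arbitrary. Choose $a$ such that $\cI_W(aA)$ is globally
generated, and intersect $e-j$ very general divisors defined by its
sections. This linear system has no base points outside $W$. So the
intersection is proper, and its components other than $W$ lie in none
of the countably many proper closed subsets
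$(X\setminus U)\cup D_l$. We get a relation
$$
a^{e-j}A^{e-j}\cap[X]=b[W]+\sum b_i[W_i]
$$
in $CH_{\nu+j}(X)$, with $b,b_i>0$ and all $W_i$ good.

If $W$ is good, then $b\gamma(W)+\sum b_i\gamma(W_i)=a^{e-j}\gamma=0$
is a sum of non-negative terms. Hence $\gamma(W)=0$ and $\sigma(W)=0$.
For arbitrary $W$, the same relation and~\eqref{segre} now give
$b\,\sigma(W)=0$. So $\int_\alpha\sigma_j\cap z=0$ for all $j\ge1$ and
all $z$. Each $c_j(\cV)$, $j\ge1$, is a polynomial without constant
term in $\sigma_1,\sigma_2,\dots$, and the theorem follows.
\end{proof}

\section{Reduction argument}

We start with the case of maximal nef dimension.

\begin{proof}[Proof of Theorem~\ref{main}]
There is nothing to prove if $\nu=d$, so let $e\ge1$. Since the nef
dimension is maximal, $\nu\ge1$. By Proposition~\ref{sing}, the open
set $U=X_\reg$ is large. Let $M_l$ be as in Corollary~\ref{jets}(ii).
The bundles $\cP^l(M_l|_U)$ form a jet system for $\Omega^1_U$. By
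Theorem~\ref{flat},
$\gamma=K\cdot\alpha^\nu\cdot A^{e-1}\ge0$. On the other hand,
$$
0\le(\alpha-K-B)\cdot\alpha^\nu\cdot A^{e-1}
=-\gamma-B\cdot\alpha^\nu\cdot A^{e-1}.
$$
So both terms on the right vanish. By~\eqref{sub} the support of $B$
is negligible, which completes (1). Since $\gamma=0$,
Theorem~\ref{flat} gives (2).
\end{proof}

Corollary~\ref{charp} is the case $B=0$, $\alpha=K$. For
Theorem~\ref{bound} we work over $\C$ and use the following four
results.

\begin{itemize}
\item[(A)] A projective klt pair with $\R$-boundary and
pseudo-effective log canonical divisor has a good minimal model. In
particular a nef log canonical divisor is semi-ample
(\cite{OA1}, \cite[Theorem 1.1]{HJL}). For a $\Q$-factorial pair, such
a model is then reached by a Minimal Model Program with ample scaling
\cite[Theorem 1.9]{Bi}.
\item[(B)] Let $f\colon X\to Y$ be a contraction of normal projective
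varieties, with $Y$ $\Q$-factorial. A pseudo-effective real class
which is numerically trivial on all fibres is the pullback of a class
on $Y$ \cite[Theorem 1.2]{Le}.
\item[(C)] Let $f\colon X\to Y$ be a contraction of smooth projective
varieties whose general fibre has torsion canonical class. For some
$b>0$, the double dual of $f_*\cO(bK_{X/Y})$ is a line bundle of
non-negative Iitaka dimension \cite[Theorem 1.1]{Ka}.
\item[(D)] A projective klt variety $S$ with $K_S\equiv0$ has a finite
cover $S_0\times S_1\times\dots\times S_t\to S$, \'etale in
codimension one, where $S_0$ is abelian and each $S_i$, $i\ge1$, has
trivial canonical class and stable tangent sheaf~\cite{Dr,GGK,HP}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{bound}]
Put $n=n(\alpha)$ and $r=d-n$. We must show that $\Phi(X)$ is
$\alpha$-null if $\Phi$ has degree $j>r$. This is clear if $\nu=0$,
since then $r=d$. It follows from Theorem~\ref{main} if $r=0$. So we
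assume $\nu\ge1$ and $r\ge1$; then $e\ge1$. For a divisor class $D$ on
$X$, write $\deg D=D\cdot\alpha^\nu\cdot A^{e-1}$. Since $K$ and
$\alpha-K$ are pseudo-effective and $\deg\alpha=0$, we have
$\deg K=0$.

{\em Step 1: a model of the nef reduction.} Flatten the nef reduction
over a smooth base $Y$, then normalize and resolve the total space. We
obtain a birational morphism $\pi\colon X'\to X$ and a contraction
$f\colon X'\to Y$ of smooth projective varieties such that:
\begin{itemize}
\item[(i)] $\pi$ is an isomorphism near a general fibre $F$ of $f$.
\item[(ii)] Every prime divisor whose image in $Y$ has codimension at
least two is $\pi$-exceptional.
\item[(iii)] $\pi^*\alpha=f^*\beta$ for a nef class $\beta$ of maximal
nef dimension on $Y$.
\end{itemize}
For (iii), note that on the flat model the pullback of $\alpha$ is nef
and has degree zero on all fibres. It is therefore numerically trivial
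on them, and (B) applies to the normalization. The nef dimension of
$\beta$ is maximal by Theorem~\ref{nefred}.

On a very general fibre, both $K|_F$ and $-K|_F$ are pseudo-effective.
So $K_F\equiv0$, and $K_F$ is torsion. By (C) and (ii), there is an
effective $\Q$-divisor
$$
G\sim_\Q\pi_*K_{X'/Y}=K-\pi_*f^*K_Y .
$$
Apply Corollary~\ref{jets}(ii) to $\beta$, and let
$M'_l\equiv a_l\beta+\delta'_l$ be the resulting divisors on $Y$. The
divisors $M_l=\pi_*f^*M'_l$ satisfy condition (a) of
Definition~\ref{system}. The determinant of $\cP^l(M'_l)$ has a
non-zero section, so $M'_l+\frac{l}{n+1}K_Y$ is $\Q$-linearly
equivalent to an effective divisor. Applying $\pi_*f^*$, dividing by
$l$ and letting $l\to\infty$, we get $\deg\pi_*f^*K_Y\ge0$. Since
$\deg G\ge0$ and $\deg K=0$, it follows that
\begin{equation}\label{degzero}
\deg G=\deg\pi_*f^*K_Y=0 .
\end{equation}

Let $\cT\subset T_X$ be the saturated subsheaf of rank $r$ tangent to
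the general fibres, and let $\cN\subset\Omega^1_X$ be its annihilator.
Pulling back forms from $Y$ shows that there is an effective divisor
$E$ with
$$
c_1(\cN)=\pi_*f^*K_Y+E,\qquad c_1(\cT)\sim_\Q E-G .
$$

{\em Step 2: there is a large open set $U$, disjoint from $E$, on
which $\cT$ is a subbundle of $T_U$ and $\Phi(\cT)=0$ in
$CH^j(U)_\Q$.}

Choose a rational $\epsilon>0$ with $(X,\epsilon G)$ klt. By (A), the
divisor $K$ is $\Q$-linearly equivalent to an effective one, and a
Minimal Model Program for $K+\epsilon G$ ends with a good minimal
model $(X_1,\epsilon G_1)$. Write
$K_{X_1}+\epsilon G_1\sim_\Q h^*H$, where $h\colon X_1\to Z$ is a
contraction and $H$ is ample.

By~\eqref{degzero} and~\eqref{sub}, every effective
$D\sim_\Q K+\epsilon G$ has negligible support. Fix one such $D$, and
put $U=X\setminus\Supp D$. Every curve contracted in the program lies
in the transform of $D$, so $U$ is also an open subset of $X_1$. A
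proper closed subset of $Z$ lies in the support of an effective
divisor $\Q$-linearly equivalent to $H$. Its preimage in $U$ then lies
in the support of an effective $D'\sim_\Q K+\epsilon G$. Hence $U$
stays large if we replace it by the preimage of a dense open subset of
$Z$.

We have $D|_F\equiv0$ for a general fibre $F$. So $F$ lies in $U$ and
is contracted by $h$. Let $S$ be the geometric generic fibre of $h$.
It is a klt variety over a field isomorphic to $\C$. Up to $\Q$-linear
equivalence, $K_S$ and $G_1|_S$ are effective and
$K_S+\epsilon G_1|_S$ is trivial, so both are trivial. The map
$X\dashrightarrow X_1$ extracts no divisors. Therefore $\cT$ induces a
saturated subsheaf $\cT_S\subset T_S$ with
$c_1(\cT_S)\sim_\Q E_1|_S\ge0$, where $E_1$ is the transform of $E$.

Let $S'=S_0\times\dots\times S_t\to S$ be a cover as in (D). For a
product polarization,
$$
T_{S'}=\cO^{\oplus\dim S_0}\oplus
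\bigoplus_{i\ge1}\mathrm{pr}_i^*T_{S_i}
$$
is a direct sum of stable reflexive sheaves of slope zero. The
reflexive pullback of $\cT_S$ is a saturated subsheaf of non-negative
slope. So its slope is zero, it is a direct summand, and it is
isomorphic to
$$
\cO^{\oplus a}\oplus\bigoplus_{i\in I}\mathrm{pr}_i^*T_{S_i},
\qquad\text{where}\quad a+\sum_{i\in I}\dim S_i=r .
$$
In particular $E_1|_S=0$. By purity, the cover is \'etale over
$S_\reg$. Hence $\cT_S$ is a subbundle of $T_S$ over $S_\reg$. On the
preimage of $S_\reg$, its Chern classes come from the smooth variety
$\prod_{i\in I}(S_i)_\reg$, of dimension at most $r<j$. Pushing
forward, we get $\Phi(\cT_S)=0$ in $CH^j(S_\reg)_\Q$.

The geometric generic fibre of $U\to Z$ lies in $S_\reg$. Rational
Chow groups inject under algebraic field extensions, and those of the
generic fibre are the direct limit of those over the open subsets of
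$Z$. So all three assertions hold after shrinking $Z$.

{\em Step 3: the bundle $\cN|_U$ has a jet system.} The sections of
$M'_l$, viewed as rational functions on $Y$, pull back to sections of
$M_l$. Let $\cE_l\subset\cP^l(M_l|_U)$ be the saturation of the
subsheaf generated by the jets of these sections. Condition (c) holds
by construction. We check (b) in the analytic topology, for the
filtration induced by that of $\cP^l(M_l|_U)$.

By Step 2, each point of $U$ has a polydisc neighbourhood on which
$\cT$ is tangent to the fibres of a coordinate projection
$y=(y_1,\dots,y_n)$. On this polydisc, rational functions pulled back
from $Y$ are meromorphic functions of $y$ alone. Every component of
$M_l$ is a component of the divisor of such a function. So $M_l$ is
locally the divisor of a meromorphic function of $y$. In the resulting
trivialization, our sections are holomorphic functions of $y$.

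The jets of all holomorphic functions of $y$ span the subbundle
$y^*\cP^l(\cO_{\C^n})$ of $\cP^l(\cO)$, whose graded pieces are
$\Sym^i\cN$, $0\le i\le l$. This subbundle contains the jets of our
sections. It is generated by them at a general point, because $M'_l$
generates $l$-jets at a general point of $Y$. Hence it coincides with
$\cE_l$, and (b) follows.

{\em Step 4: conclusion.} Since $E\cap U=\emptyset$,
equation~\eqref{degzero} gives $\deg c_1(\cN)=0$. By
Theorem~\ref{flat}, all Chern classes of $\cN|_U$ of positive degree
are $\alpha$-null. As $c(T_U)=c(\cT)\,c(\cN^\vee)$, the class
$\Phi(T_U)-\Phi(\cT)$ lies in the ideal they generate. By Step 2,
$\Phi(T_U)$ is $\alpha$-null. Since $U$ is large, so is $\Phi(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy}]
We may assume $\alpha\ne0$. Theorem~\ref{bound} gives
$n(\alpha)\le\nu$. So the class $\beta$ of Step 1 has numerical
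dimension $\dim Y$, that is, it is big. Hence $\alpha$ is the class of
an effective $\R$-divisor $D$. For small $\epsilon>0$ the pair
$(X,\epsilon D)$ is klt, and $K+\epsilon D\equiv\epsilon\alpha$ is
nef. It is semi-ample by (A).
\end{proof}

\begin{example}\label{sharp}
(1) Let $X$ be the blow-up of $\mathbb P^2$ at nine very general
points, and let $\alpha=-K$. Then $\alpha-K$ is nef, $\nu=1$ and
$n(\alpha)=2$. So the assumptions of Theorem~\ref{main} do not imply
that $\alpha$ is big, even for rational $\alpha$.

(2) Let $T$ be a complex abelian surface with a nef class $\beta$ of
square zero which spans an irrational ray. Let $F$ be a smooth
projective variety of dimension $r\ge2$ with $K_F\sim0$ and
$c_r(F)\ne0$. On $X=F\times T$, the pullback $\alpha$ of $\beta$ has
$\nu=1$ and $c_r(X)\cdot\alpha\not\equiv0$, while
$n(\alpha)=2=\dim X-r$. So Theorem~\ref{bound} is sharp. Since
$\alpha$ is not semi-ample, the degree $\dim X-\nu$ in
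Corollary~\ref{cy} cannot be lowered by one.
\end{example}

We end with an application in which nothing is assumed about the
canonical class. The inequality below also follows from the
bend-and-break theorem of Miyaoka and Mori~\cite{MM}. The method above
gives it without deforming curves, and determines the case of
equality.

\begin{thm}
Let $X$ be a smooth projective variety of dimension $d$ in any
characteristic, and let $A$ be an ample divisor. Let $\alpha$ be a nef
real class of maximal nef dimension, with $\nu<d$. Then
$$
K\cdot\alpha^\nu\cdot A^{d-\nu-1}\ge0,
$$
and equality holds if and only if $c_j(X)\cdot\alpha^\nu\equiv0$ for
all $j\ge1$.
\end{thm}

\begin{proof}
We may assume that $A$ is very ample. By Corollary~\ref{jets}(ii), the
bundles $\cP^l(M_l)$ form a jet system for $\Omega^1_X$.
Theorem~\ref{flat} gives the inequality and the implication from left
to right. The converse is the case $j=1$.
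\end{proof}

\end{document}
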